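\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\vr}{\varrho}

\begin{document}

\title{\bf Operator damping and sharp $L^p$ estimates for degenerate oscillatory integral operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Newton polygon $L^p$ estimates for one-dimensional oscillatory integral operators to smooth phases in any number of variables, with an arbitrarily small loss in the exponent. If the left projection of the canonical relation has a corank one singularity of type $l-1$, the norm on $L^p(\R^d)$ has the exact order $\la^{-d/p}$ for $p>l+1$, and this threshold cannot be lowered in general. We also prove the corresponding $L^p$ estimates for Fourier integral operators. The usual damping factors are replaced by spectral cut-offs of iterated commutators.
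\end{abstract}

\section{Introduction}

The subject of this paper is the operator
\begin{equation}\label{T}
T_\la f(x)=\int e^{i\la S(x,y)}\varphi(x,y)f(y)\,dy
\end{equation}
in an arbitrary number of variables. Here $\la$ is large, $S$ is smooth and real-valued, and $\varphi$ is smooth and supported near the origin. We ask how fast the norm $\|T_\la\|_p$ on $L^p$ tends to zero. Put $p^*=\max\{p,p'\}$. If $x,y\in\R^d$ and $\det S_{xy}\ne0$, H\"ormander's theorem \cite{H73} and interpolation give the rate $\la^{-d/p^*}$. For $d=1$, degenerate phases are well understood. The Newton polygon of $S$ determines the $L^2$ decay, by Phong--Stein \cite{PS97} and Greenblatt \cite{Gr}. Xiao \cite{X} proved that
\begin{equation}\label{xiao}
\|T_\la\|_p\le C\la^{-\frac1{k+l}},\qquad p=\frac{k+l}{k},
\end{equation}
if $S$ is real-analytic and $\partial_x^k\partial_y^lS(0)\neq0$ with $k,l\ge1$. Shi, Xu and Yan \cite{SXY} derived \eqref{xiao} from damping estimates, and their paper is our starting point.

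For $d\ge2$, degeneracy is measured by the singularities of the maps $\pi_L=(x,S_x)$ and $\pi_R=(y,-S_y)$; see the survey \cite{GS02b}. Sharp $L^p$ estimates were obtained by Greenleaf--Seeger \cite{GS99} when both maps are folds, and by Comech \cite{C} when one is a fold and the other is of finite type. The analogues for Fourier integral operators are due to Smith--Sogge \cite{SS} and Comech--Cuccagna \cite{CC}. Seeger \cite{Se93,Se98} treated Radon transforms of any finite type in the plane. For $L^2$ estimates at singularities of type two see \cite{GS02a}, and for other classes of phases in several variables see \cite{HS,Xu}. To our knowledge, no extension of \eqref{xiao} to singularities of arbitrary type has appeared.

To state one, write $x=(x',s)\in\R^r\times\R^m$ and $y=(y',t)\in\R^r\times\R^n$, where $r\ge0$ and $m,n\ge1$, and assume
\begin{equation}\label{block}
\det S_{x'y'}(0)\ne0 .
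\end{equation}
There are unique vector fields $R_i\in\partial_{s_i}+\operatorname{span}\partial_{x'}$ and $L_j\in\partial_{t_j}+\operatorname{span}\partial_{y'}$ with $R_iS_{y'}=0$ and $L_jS_{x'}=0$. Put
\[
H_{ij}=L_jS_{s_i}=R_iS_{t_j}=S_{s_it_j}-S_{s_iy'}(S_{x'y'})^{-1}S_{x't_j}.
\]
The main case is $m=n=1$. Then $L$ and $R$ are the kernel fields of $\pi_L$ and $\pi_R$, and $H=\det S_{xy}/\det S_{x'y'}$. The following definition is modelled on \cite[\S\S2.5, 3]{GS02b}.

\begin{defn}\label{polygon}
A pair $(k,l)$ of positive integers is a \emph{type} if $V_1\cdots V_{k+l-2}H_{ij}(0)\ne0$ for some $i,j$ and some sequence consisting of $k-1$ fields from $\{R_1,\dots,R_m\}$ and $l-1$ fields from $\{L_1,\dots,L_n\}$, in any order. The \emph{Newton polygon} $\cN$ is the convex hull of the quadrants $(k,l)+[0,\infty)^2$ over all types. If $\cN\neq\emptyset$ and $1<p<\infty$, we put $\sigma(p)=1/(k+l)$, where $(k,l)$ is the point of $\partial\cN$ on the ray through $(1/p,1/p')$.
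\end{defn}

\begin{theorem}\label{main}
Assume \eqref{block} and $\cN\ne\emptyset$. If $\varphi$ is supported close enough to the origin, then for all $1<p<\infty$ and $\epsilon>0$,
\begin{equation}\label{mainest}
\|T_\la\|_p\le C_{p,\epsilon}\,\la^{-\frac r{p^*}-\sigma(p)+\epsilon}.
\end{equation}
\end{theorem}

For every polygon and every $r$ there is a phase with $m=n=1$ for which the exponent is optimal for all $p$ (Remark \ref{sharp}). In one range we can remove the $\epsilon$ and find the exact order for each individual phase.

\begin{theorem}\label{exact}
Assume \eqref{block} with $m=n=1$, and let $d=r+1$. If $L^{l-1}H(0)\ne0$ for some $l\ge2$, and $\varphi$ has small support with $\varphi(0)\ne0$, then
\[
\|T_\la\|_p\approx\la^{-d/p},\qquad l+1<p<\infty .
\]
\end{theorem}

Nothing is assumed here about $\pi_R$, and the set $\{H=0\}$ need not be smooth. The phase $x'\cdot y'+st^l$ shows that the conclusion can fail for every $p<l+1$.

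Now let $\cC\subset(T^*\R^d\setminus0)\times(T^*\R^d\setminus0)$, $d\geq 2$, be a homogeneous canonical relation whose two projections to $\R^d$ are submersions. Suppose that $d\pi_L$ has corank one at $c\in\cC$. Define $\cN$ and $\sigma$ at $c$ as above, using $H=\det d\pi_L$ and nonvanishing kernel fields $L,R$ of $\pi_L,\pi_R$. Such fields are unique up to nonvanishing factors and the addition of fields divisible by $H$ \cite[\S2.1]{GS02b}. By Leibniz's rule, $\cN$ does not depend on these choices.

\begin{theorem}\label{fio}
Assume $\cN\ne\emptyset$. Let $F$ be a Fourier integral operator of order $\mu$ associated with $\cC$, with compactly supported kernel and wave front relation in a small conic neighborhood of $c$. Then $F$ is bounded on $L^p$, $1<p<\infty$, provided that
\[
\mu<\sigma(p)-\tfrac12-(d-2)\big|\tfrac12-\tfrac1p\big| .
\]
\end{theorem}

If $\pi_L$ has type $l-1$ and $p\ge l+1$, this is the Seeger--Sogge--Stein range \cite{SSS} for canonical graphs, apart from its endpoint. For Radon transforms over hypersurfaces, the theorem gives a gain of any number of derivatives below $(d-2)/p^*+\sigma(p)$.

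At $p=2$, Theorem \ref{main} gives up to $\epsilon$ the exponents expected in \cite{C,GS02b}. Our concern is the case $p\ne2$, which does not follow from these. For the type $(1,l)$, interpolation of the best $L^2$ bound with $L^\infty$ gives only the exponent $(d-1+1/l)/p$, and so never reaches Theorem \ref{exact}. Two limitations should be noted. Because of the $\epsilon$, we do not recover the endpoint estimate \eqref{xiao}. Also, a particular phase may decay faster than its polygon predicts, owing to curvature or to higher corank.

The proof in \cite{SXY} inserts a factor $|D(x,y)|^z$ into the kernel. This improves the $L^2$ bound when $\operatorname{Re}z>0$ and preserves an $L^1$-type bound for some $\operatorname{Re}z<0$. In higher dimensions, such factors behave badly. For $S=(|x-y|^2-1)^2$ in the plane, testing against constants shows that damping by $|\det S_{xy}|^{1/2}$ gives decay at best $\la^{-3/4}$. Thus the Phong--Stein damping theorem \cite{PS98} has no direct analogue. Moreover, the method of \cite{C} resolves $H$ only down to the size $\la^{-1/2}$, while the type $(1,l)$ requires the size $\la^{-(l-1)/l}$.

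We therefore regard $H$ and its derivatives as symbols of iterated commutators, and we damp by functions of these self-adjoint operators. The resulting $L^2$ estimate holds at all scales. It combines a positive commutator argument in the manner of Kato \cite{K} and Mourre \cite{M} with an induction on scales in the spirit of \cite{BG}. The new cut-offs do not localize the kernel pointwise, so the $L^\infty$ estimate requires a separate argument with wave packets. The division into a part with short rows and a part with short columns is related to ideas in \cite{CCW,TW}, and the freezing of $s$ and $t$ goes back to \cite{GS94}.

Section 2 develops a functional calculus, and Section 3 proves the $L^2$ damping estimate. Section 4 contains the decomposition and the $L^\infty$ estimate. The three theorems are proved in Sections 5 and 6. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\la$, and $a\approx b$ if also $b\lesssim a$. Given a small $\epsilon>0$, we write $a\lessapprox b$ if $a\le C_\epsilon\la^{C\epsilon}b$ with $C$ independent of $\epsilon$. For operators and vectors, $O(\cdot)$ refers to the norm.

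\section{Preliminaries}

Let $\mathcal H$ be the space of $L^2$ functions on a Euclidean space with values in a Hilbert space. Let $\mathcal D\subset\mathcal H$ consist of the functions with all derivatives in $\mathcal H$. We consider operators $c\cdot D+B$, where $c$ is a real vector, $D=-i\nabla$, and $B$ is a self-adjoint operator-valued function that is bounded together with all its derivatives. This class is closed under $i[\cdot,\cdot]$, and its members are essentially self-adjoint on $\mathcal D$. The unitary operators $\exp(i\sum\omega_jA_j)$ formed from them preserve $\mathcal D$, and act on it smoothly in $\omega$ with polynomial growth. The computations below are made on $\mathcal D$.

\begin{defn}
A \emph{system} is a family $(A_e)$ of such operators, indexed by letters $X_1,\dots,X_n$, $Y_1,\dots,Y_m$. For words in these letters put $A_{ew}=i[A_e,A_w]$. A word has \emph{degree} $(k,l)$ if it contains $k$ letters $Y$ and $l$ letters $X$. The system is \emph{$(N,\eta)$-nilpotent} if $\|A_w\|\le\eta$ whenever $N<|w|\le2N$.
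\end{defn}

Fix an $(N,\eta)$-nilpotent system with $\eta\le1$. Let $W$ be either the set of all words of length at most $N$, or the set of those among them that end in a letter $X$. For $0<\hbar\le1$ put $z=(\hbar A_w)_{w\in W}$. If $b(\zeta)=\int\hat b(\omega)e^{i\omega\cdot\zeta}d\omega$ belongs to $C_0^\infty(\R^W)$, define
\[
b[z]=\int\hat b(\omega)e^{i\omega\cdot z}\,d\omega .
\]
This is the Weyl functional calculus \cite{A}; for its use on nilpotent groups see \cite{Me}. Note that $\|b[z]\|\le\|\hat b\|_1$ and $b[z]^*=\bar b[z]$. Constants in this section depend on the system only through $N$, $m$ and $n$.

\begin{lemma}\label{calc}
Uniformly for $b$ in a bounded subset of $C_0^\infty$, we have
\begin{align}
z_w\,b[z]&=(\zeta_wb+\hbar D_wb)[z]+O(\hbar\eta),&&w\in W,\label{mult}\\
i[A_w,b[z]]&=(V_wb)[z]+O(\hbar\eta),&&|w|\le N,\label{comm}\\
e^{i\omega\cdot z}b[z]&=(e^{i\omega\cdot\zeta}b)[z]+O(\hbar|\omega|\langle\omega\rangle^C).\label{expo}
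\end{align}
Here $D_w$ is a differential operator whose coefficients are polynomials in $\zeta$ and $\hbar$, and $V_w$ is a linear vector field. For a letter $e$, we have $V_e=\sum_{w\in W,\,|w|<N}\zeta_{ew}\,\partial/\partial\zeta_w$.
\end{lemma}

\begin{proof}
By the Jacobi identity, $i[A_w,A_{w'}]$ is an integer combination of operators $A_{w''w'}$ with $|w''|=|w|$. Discarding the words longer than $N$, we obtain universal length-raising matrices $J_w$ on $\R^W$ such that
\begin{equation}\label{jac}
i[A_w,\omega\cdot z]=(J_w\omega)\cdot z+O(\hbar\eta|\omega|).
\end{equation}
We use Duhamel's formula $\delta e^{iZ}=i\int_0^1e^{i\tau Z}(\delta Z)e^{i(1-\tau)Z}d\tau$, both for $\delta=i[A_w,\cdot]$ and for derivatives in $\omega$. Comparing the two gives
\[
i[A_w,e^{i\omega\cdot z}]=(J_w\omega)\cdot\partial_\omega e^{i\omega\cdot z}+O(\hbar\eta|\omega|).
\]
Integration against $\hat b$ yields \eqref{comm} with $V_w=(J_w^t\zeta)\cdot\partial_\zeta$.

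Next let $J=\hbar\sum\omega_wJ_w$, a nilpotent matrix. Differentiate $e^{i\tau'\omega\cdot z}\big((e^{(\tau-\tau')J}\omega')\cdot z\big)e^{-i\tau'\omega\cdot z}$ in $\tau'$ and use \eqref{jac}. For $|\omega'|=1$ and $0\le\tau\le1$ this gives
\[
e^{i\tau\omega\cdot z}(\omega'\cdot z)e^{-i\tau\omega\cdot z}=(e^{\tau J}\omega')\cdot z+O(\hbar\eta\langle\omega\rangle^C).
\]
With $\Theta=\int_0^1e^{\tau J}d\tau$, Duhamel's formula now shows that
\[
(\omega'\cdot z)e^{i\omega\cdot z}=-i(\Theta^{-1}\omega')\cdot\partial_\omega e^{i\omega\cdot z}+O(\hbar\eta\langle\omega\rangle^C).
\]
The matrix $\Theta^{-1}-I$ is $\hbar$ times a polynomial in $\omega$ and $\hbar$. Integration by parts against $\hat b$ therefore gives \eqref{mult}. Finally, \eqref{expo} follows by differentiating $e^{-i\tau\omega\cdot z}(e^{i\tau\omega\cdot\zeta}b)[z]$ in $\tau$ and using \eqref{mult}.
\end{proof}

By a \emph{symbol} we mean a real function $b\in C_0^\infty(\R^W)$ with $|\partial^\nu b|\le C_\nu\langle\zeta\rangle^{-|\nu|}$. Estimates for symbols may depend on the $C_\nu$, but not on the size of the support.

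\begin{lemma}\label{symb}
Let $a$ and $b$ be symbols and let $w\in W$.
\begin{enumerate}
\item[\rm(i)] $a[z]b[z]=(ab)[z]+O(\hbar)$, and $\|b[z]\|\le2\sup|b|+O(\hbar^{1/2})$.
\item[\rm(ii)] $i[A_w,b[z]]=(V_wb)[z]+O(\hbar)$.
\item[\rm(iii)] If $|\zeta_w|\ge c\langle\zeta\rangle$ on $\supp b$, then $b[z]=(b/\zeta_w)[z]\,z_w+O(\hbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose dyadically, $b[z]=\sum_{j\ge0}b_j[2^{-j}z]$ with the $b_j$ bounded in $C_0^\infty$. Lemma \ref{calc} applies to the $j$th term with $2^{-j}\hbar$ in place of $\hbar$. Summing the errors gives (ii) and the adjoint of (iii).

For $j'\ge j$, integrate \eqref{expo} at the frequency $2^{j-j'}\omega$ against $\hat a_{j'}(\omega)$. The product formula for $a_{j'}[2^{-j'}z]\,b_j[2^{-j}z]$ then holds with error $O(2^{-j'}\hbar)$. For $j'<j$ take adjoints. The errors sum to $O(\hbar)$. For the norm bound, let $b_*=\sup|b|>0$ and choose $a=(4b_*^2-b^2)^{1/2}-2b_*$. Then $b[z]^2+(2b_*+a[z])^2=4b_*^2+O(\hbar)$. (The same argument works with any positive upper bound for $|b|$ in place of $b_*$, and the constant may depend on that bound.)
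\end{proof}

\begin{lemma}\label{spec}
Let $b$ range over a bounded set of real functions in $C_0^\infty$, let $w\in W$, and let $1\le\vr\le1/\hbar$. Then for every $j$,
\[
\|b[z]\,\one_{\{|z_w|>\vr\}}\|\le C_j(\vr^{-j}+\eta).
\]
If $|\zeta_w|\ge c$ on $\supp b$, the same bound holds for $b[z]\,\one_{\{|z_w|<1/\vr\}}$.
\end{lemma}

\begin{proof}
Let $\one$ denote the spectral projection in question. In the first case, $\|\one b[z]\|\le\vr^{-1}\|\one z_wb[z]\|$. In the second case, $\|\one z_w\|\le\vr^{-1}$, and we apply \eqref{mult} to $b/\zeta_w$. In both cases \eqref{mult} gives
\[
\|\one b[z]\|\le\vr^{-1}\big(\|\one b'[z]\|+\|\one b''[z]\|\big)+C\eta,
\]
where $b',b''$ are bounded in $C_0^\infty$ and supported in $\supp b$. Iterate and take adjoints.
\end{proof}

\begin{lemma}\label{poly}
If $\Pi\ne0$ is a polynomial on $\R$ of degree at most $N$, then $|\{|\Pi|\le\delta|\Pi'|\}|\le2N^2\delta$. For a nonzero polynomial of bounded degree in several variables, the part of $\{|\Pi|\le\delta|\nabla\Pi|\}$ in a fixed ball has measure $O(\delta)$.
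\end{lemma}

\begin{proof}
We have $\Pi'/\Pi=\sum(\tau-\tau_j)^{-1}$, where the $\tau_j$ are the complex roots. Hence every point of the first set is within $N\delta$ of a root. The second statement follows by Fubini's theorem.
\end{proof}

\section{$L^2$ Estimates with Operator Damping}

Fix a smooth $\gamma:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$. For a given system put
\[
\|u\|_X=\|u\|+\sum_j\|A_{X_j}u\|,\qquad\|v\|_Y=\|v\|+\sum_i\|A_{Y_i}v\|.
\]
We write $\|u\|_{\beta X}$ and $\|v\|_{\alpha Y}$ when the operators are multiplied by $\beta$ and $\alpha$.

\begin{theorem}\label{damp}
Let $w$ have degree $(k,l)$ with $k,l\ge1$ and $k+l\le N$, and let $0<\kappa<1/(2\max\{k,l\})$. For every $(N,1)$-nilpotent system and every $M>0$,
\begin{equation}\label{dampest}
|\langle\gamma(A_w/M)v,u\rangle|\le CM^{-\kappa}\|u\|_X\|v\|_Y,\qquad u,v\in\mathcal D,
\end{equation}
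where $C=C(N,m,n,\kappa)$.
\end{theorem}

\begin{proof}
Let $\mathcal B(M)\le1$ be the best constant in front of $\|u\|_X\|v\|_Y$, taken over all such systems. We shall show that for $K\ge2$ and $M\ge M_0(K)$,
\begin{equation}\label{rec}
\mathcal B(M)\le CK^{-1/2}\big(\mathcal B(MK^{-l})+\mathcal B(MK^{-k})\big)+C_KM^{-1},
\end{equation}
with $C$ independent of $K$. Choose $K$ so that $2CK^{\kappa\max\{k,l\}-1/2}\le1/2$. Then \eqref{dampest} follows by induction on the size of $M$.

Normalize $\|u\|_X=\|v\|_Y=1$. Apply Section 2 to the system $(A_e/K)$, with all words of length at most $N$ and with $\hbar=K^{k+l}/M$. Then $G:=\gamma(A_w/M)=\gamma(z_w)$. Since $1-\gamma\in C_0^\infty$, Fourier inversion and Lemma \ref{symb} give
\begin{equation}\label{Gcomm}
\|[G,b[z]]\|\le C\|[z_w,b[z]]\|\le C\hbar
\end{equation}
for every symbol $b$.

Take a smooth partition of unity $1=b_0+\sum_{w'\in W}b_{w'}$, independent of $K$. Here $b_0$ is supported in the unit ball and equals $1$ near $0$. Each $b_{w'}$ is homogeneous of degree $0$ for large $\zeta$, and $|\zeta_{w'}|\ge c\langle\zeta\rangle$ on its support. Multiply all these functions by $b_0(\zeta/\Lambda)$, keeping their names. Our bounds will be uniform in $\Lambda$, and $b_0[z/\Lambda]\to I$ strongly as $\Lambda\to\infty$. It thus suffices to estimate $\langle Gv,b[z]u\rangle$ for each member $b$ of the partition.

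\medskip\noindent\textbf{Case (i) $b=b_0$.} Since $\gamma(\zeta_w)b_0=0$, \eqref{expo} gives $Gb_0[z]=O(\hbar)$.

\medskip\noindent\textbf{Case (ii) $b=b_e$ for a letter $e$.} If $e$ is a letter $X$, then $\|b[z]u\|\le C\hbar$ by Lemma \ref{symb}(iii). If $e$ is a letter $Y$, use \eqref{Gcomm} and the same bound for $\|b[z]v\|$.

\medskip\noindent\textbf{Case (iii) $b=b_{ew'}$, where $e$ is a letter $X$.} Let $a$ be any symbol, independent of $K$, that is supported in $\supp b$. Let $\Phi_\tau$ be the flow of $V_e$. The function $\Pi(\tau)=(\Phi_\tau\zeta)_{w'}$ is a polynomial of degree at most $N$, with derivative $(\Phi_\tau\zeta)_{ew'}$. Whenever $a(\Phi_\tau\zeta)\ne0$, we have $\Pi'(\tau)\neq0$ and $|\Pi'(\tau)|\ge c|\Pi(\tau)|$. By Lemma \ref{poly}, the symbols
\[
a_1=\int_0^K\Big(1-\frac\tau K\Big)a^2\circ\Phi_\tau\,d\tau,\qquad a_2=\int_0^Ka^2\circ\Phi_\tau\,d\tau
\]
are bounded independently of $K$, although the bounds for their derivatives depend on $K$. They satisfy $a^2=-V_ea_1+K^{-1}a_2$. For $M\ge M_0(K)$, Lemma \ref{symb} therefore gives
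\[
\|a[z]u\|^2=-K^{-1}\langle i[A_e,a_1[z]]u,u\rangle+K^{-1}\langle a_2[z]u,u\rangle+O_K(\hbar)\le CK^{-1}.
\]
Apply this with $a=b$ and with $a=V_{X_j}b$. By Lemma \ref{symb}(ii), we obtain $\|b[z]u\|_{X/K}\le CK^{-1/2}$. Dividing only the operators $A_{X_j}$ by $K$ preserves $(N,1)$-nilpotency and multiplies $A_w$ by $K^{-l}$. Hence
\[
|\langle Gv,b[z]u\rangle|\le CK^{-1/2}\mathcal B(MK^{-l}).
\]

\noindent\textbf{Case (iv) $b=b_{ew'}$, where $e$ is a letter $Y$.} Move $b[z]$ onto $v$ by \eqref{Gcomm}, and argue as in Case (iii). This gives the term containing $\mathcal B(MK^{-k})$ and completes the proof of \eqref{rec}.
\end{proof}

We now attach a system to the phase. Put $\xi=S_{x'}$ and $\xi_0=S_{x'}(0)$. By \eqref{block}, $(x',\xi,s,t)$ are coordinates near the origin. Let them range over a small ball $\Omega$ centered at $(0,\xi_0,0,0)$. Write $S_{s_i}=q_i(x',\xi,s,t)$ on $\Omega$, with $q_i\in C_0^\infty$ real. Differentiating this identity in $y'$ and in $x'$ shows that, in the new coordinates,
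\begin{equation}\label{fields}
L_j=\partial_{t_j},\qquad R_i=\partial_{s_i}-\partial_\xi q_i\cdot\partial_{x'}+\partial_{x'}q_i\cdot\partial_\xi,\qquad H_{ij}=\partial_{t_j}q_i .
\end{equation}
Let $\Op(a)$ be the Weyl operator $a(x',\la^{-1}D_{x'},s,t)$. We use the standard boundedness and composition theorems for these operators \cite[Ch.~4]{Z}. On $\mathcal H=L^2(ds\,dt;L^2(dx'))$ consider the system
\[
P_{X_j}=D_{t_j},\qquad P_{Y_i}=D_{s_i}-\la\Op(q_i).
\]
From now on, the norms $\|\cdot\|_X$ and $\|\cdot\|_Y$ refer to this system. For $|w|\ge2$ we have $P_w=\la\Op(h_w)$, where $h_w$ is bounded in the Schwartz space and $h_{X_jw}=\partial_{t_j}h_w$. By \eqref{fields}, $h_{Y_iX_j}=H_{ij}$ and $h_{Y_iw}=R_ih_w+O(\la^{-1})$ on $\Omega$. Each vertex of $\cN$ is a type. After shrinking $\Omega$, it is therefore the degree of a word $w$ with $|h_w|\ge c$ on $\Omega$. We call $w$ a \emph{vertex word}.

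Fix a small $\epsilon>0$ and put $\vr=\la^\epsilon$. Consider any system whose members have the form $cP_w$, with $|c|\le1/\vr$ and $|w|$ bounded. Its words of length $j\ge2$ have norm $O(\la\vr^{-j})$. Consequently:
\begin{equation}\label{nil}
\text{for any $B$, such a system is $(N,\la^{-B})$-nilpotent if $N\ge(B+2)/\epsilon$ and $\la$ is large.}
\end{equation}

Choose a neighborhood $\mathcal O$ of $x=0$ and a real $\theta(\xi,t)\in C_0^\infty$, equal to $1$ near $(\xi_0,0)$, such that $\overline{\mathcal O}\times\supp\theta\subset\Omega$. We assume that $x\in\mathcal O$ and $\theta=1$ near $\supp\varphi$. For $f\in C_0^\infty$ and $g\in C_0^\infty(\mathcal O)$ define $v,u\in\mathcal D$ by
\[
v=U[\varphi]f=\la^{r/2}\int e^{i\la S(x,y',t)}\varphi(x,y',t)f(y',t)\,dy',\qquad u=\theta(\la^{-1}D_{x'},t)g .
\]
For fixed $s$ and $t$, the operator $U[\varphi]$ is uniformly bounded on $L^2(\R^r)$ by \cite{H73}. Stationary phase gives $\Op(a)U[\varphi]=U[a\varphi]+O(\la^{-1})$, where $a$ is evaluated at $\xi=S_{x'}$. Hence the leading terms in $P_{Y_i}v$ cancel, and
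\begin{equation}\label{uv}
\|u\|_X\lesssim\|g\|_2,\qquad\|v\|_Y\lesssim\|f\|_2,\qquad\la^{r/2}\langle T_\la f,g\rangle=\langle v,u\rangle+O(\la^{-1}\|f\|_2\|g\|_2).
\end{equation}

For a vertex word $w$ put $G_w=\gamma(\vr P_w/\la)$. Then
\begin{equation}\label{ell}
\|u-G_wu\|\lesssim\la^{-1}\|g\|_2,\qquad\|v-G_wv\|\lesssim\la^{-1}\|f\|_2 .
\end{equation}
Indeed, take $a\in C_0^\infty(\Omega)$ equal to $1$ near $\overline{\mathcal O}\times\supp\theta$. Then $\Op(a)$ fixes $u$ and $v$ up to errors of this size. For every $j$, we have $\Op(a)=\Op(h_w)^j\Op(ah_w^{-j})+O(\la^{-1})$, while $\|(I-G_w)\Op(h_w)^j\|\le(2/\vr)^j$.

\begin{lemma}\label{vertex}
Let $(k,l)$ be a vertex of $\cN$, let $0<\alpha,\beta\le1/\vr$, and let $u',v'\in\mathcal D$. Then
\begin{align*}
|\langle v',u\rangle|&\lessapprox(\la\alpha^k)^{-\frac1{2l}}\|v'\|_{\alpha Y}\|g\|_2&&\text{if }k\le l,\\
|\langle v,u'\rangle|&\lessapprox(\la\beta^l)^{-\frac1{2k}}\|f\|_2\|u'\|_{\beta X}&&\text{if }k\ge l .
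\end{align*}
\end{lemma}

\begin{proof}
For the first estimate, replace $u$ by $G_wu$ using \eqref{ell}. Then apply Theorem \ref{damp} to the system $(P_{X_j}/\vr,\,\alpha P_{Y_i})$, with $M=\la\alpha^k\vr^{-l-1}$ and $\kappa=\frac1{2l}-\epsilon$. This is permitted by \eqref{nil}. The second estimate is symmetric.
\end{proof}

\section{The Decomposition and the $L^\infty$ Estimate}

In one dimension, the operator $E_X$ below corresponds to a set whose sections in $t$ have measure about $\beta$. The operator $E_Y$ corresponds to a set whose sections in $s$ have measure about $\alpha$.

\begin{proposition}\label{dec}
Let $\la^{-1}\le\alpha,\beta\le1/\vr$, and suppose that $\la\alpha^k\beta^l\ge\vr^4$ for some vertex $(k,l)$. There are bounded self-adjoint operators $E_X,E_Y$ preserving $\mathcal D$ such that
\begin{gather}
u=E_Xu+E_Yu+O(\la^{-1}\|g\|_2),\label{split}\\
\|E_Yv\|_{\alpha Y}\lessapprox\alpha^{1/2}\|f\|_2,\qquad\|E_Xu\|_{\beta X}\lessapprox\beta^{1/2}\|g\|_2 .\label{short}
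\end{gather}
If $\beta\ge\la^{-1/2}$, then also
\begin{equation}\label{infty}
|\langle v,E_Xu\rangle|\lessapprox\beta\la^{r/2}\|f\|_\infty\|g\|_1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $A_{X_j}=\beta P_{X_j}$ and $A_{Y_i}=\alpha P_{Y_i}$. We call errors of size $O(\la^{-B})$ \emph{negligible}, where $B=r+n+2$. Choose $N$ as in \eqref{nil}, and at least as large as the lengths of the vertex words. Let $W$ be the set of words of length at most $N$ that end in a letter $X$. The errors in Lemma \ref{spec} are then negligible.

\medskip\noindent\textbf{Step 1. The decomposition.} Let $b_0\in C_0^\infty(\R^W)$ be real and equal to $1$ near $0$. Write $b_0(\zeta)-b_0(2\zeta)=\sum_{w\in W}b_w(\zeta)$, where $b_w\in C_0^\infty$ is real and $|\zeta_w|\ge c$ on $\supp b_w$. Let $\Lambda$ run through $2\vr^2,4\vr^2,\dots,\Lambda_1$, where $\Lambda_1\approx\la^2$. Since $\|A_wu\|\lesssim\la\|g\|_2$ for $w\in W$, we have
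\[
u+O(\la^{-1}\|g\|_2)=b_0[A/\Lambda_1]u=b_0[A/\vr^2]u+\sum_\Lambda\sum_{w\in W}b_w[A/\Lambda]u .
\]
Let $w$ be the vertex word of degree $(k,l)$. By Lemma \ref{spec}, we may insert $\one_{\{|A_w|\le\vr^3\}}$ in front of $u$ in the first term. On the range of this projection $|P_w|\le\la/\vr$, so the term is $O(\la^{-1}\|g\|_2)$ by \eqref{ell}.

The terms with $w=X_j$ are negligible by Lemma \ref{spec}, because all $t$-derivatives of $u$ are $O(\|g\|_2)$. So are the terms with $w=X_jX_{j'}$, for which $A_w=0$. Let $E_Y$ be the sum of the operators $b_w[A/\Lambda]$ with $w=Y_iw'$. Let $E_X$ be the sum of those with $w=X_jw'$ and $|w'|\ge2$. This proves \eqref{split}. There are $O(\log\la)$ summands, so it suffices to treat one of them. We denote it by $b[z]$, where $z=A/\Lambda$.

\medskip\noindent\textbf{Step 2. Proof of \eqref{short}.} Let $w=Y_iw'$. By Lemma \ref{spec}, $b[z]$ differs negligibly from $b[z]\one_{\{|z_{w'}|\le\vr\}}\gamma(2\vr z_w)$. Consider the two-letter system
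\[
A'_X=z_{w'}/\vr,\qquad A'_Y=P_{Y_i}/\vr .
\]
For it, $2\vr z_w=A'_{YX}/M$ with $M=(2\alpha\vr^3)^{-1}$. A unit vector $u'$ in the range of $\one_{\{|z_{w'}|\le\vr\}}$ satisfies $\|A_X'u'\|\le1$, and \eqref{dampest} extends to it by density. Thus Theorem \ref{damp}, with degree $(1,1)$, gives $\|b[z]v\|\lessapprox\alpha^{1/2}\|f\|_2$. The same holds for the functions $V_{Y_{i'}}b$, which are supported in $\supp b$. By \eqref{comm} we obtain the first half of \eqref{short}. For $w=X_jw'$, use $A'_X=P_{X_j}/\vr$ and $A'_Y=z_{w'}/\vr$ in the same way.

\medskip\noindent\textbf{Step 3. Wave packets.} Let $w=X_jw'$ with $|w'|\ge2$. The components of $z$ commute with multiplication by functions of $s$. We may therefore fix $s$; the operator bounds of Lemma \ref{spec} hold for almost every $s$. Write $g(\cdot,s)$ as a superposition of point masses $\delta_{x_0}$, and put
\[
u_\psi(x',t)=\psi(\la^{-1}D_{x'},t)\delta_{x_0}.
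\]
For \eqref{infty} it is enough to show that, uniformly in $(x_0,s)\in\mathcal O$,
\begin{equation}\label{goal}
\|U[\varphi]^*b[z]u_\theta\|_{L^1(dy)}\lessapprox\beta\la^{r/2}.
\end{equation}

Cover $\supp\theta\subset\R^{r+n}$ by boundedly overlapping cubes $Q$ of side $\beta$. Call $\psi$ \emph{adapted} to $Q$ if it is supported in $Q$ and $|\partial^\nu\psi|\le C_\nu\beta^{-|\nu|}$. Split $\theta$ into adapted functions, one for each $Q$. Below, $\psi',\psi''$ denote adapted functions that may change from line to line. We have $\|u_\psi\|\lesssim\la^{r/2}|Q|^{1/2}$, and multiplication by a component of $x'-x_0$ turns $u_\psi$ into $(\la\beta)^{-1}u_{\psi'}$. Passing to the left quantization and expanding in $x'$ at $x_0$, we obtain
\begin{equation}\label{packet}
\Op(a)u_\psi=u_{a(x_0,\cdot)\psi}+(\la\beta)^{-1}u_{\psi'}+O(\la^{-\infty}).
\end{equation}

Now $z_{w'}=\tau\Op(h_{w'})$ and $z_w=\tau\beta\Op(\partial_{t_j}h_{w'})$ for a number $\tau$. Since $w'$ contains a letter $X$ and $\Lambda\ge\vr^2$, we have $\tau\le\la\beta\vr^{-2}$. Arrange the cubes in $O(\vr^{r+n})$ groups of diameter $O(1/\vr)$. On each group let $\Pi(\xi,t)$ be a Taylor polynomial of $\tau h_{w'}(x_0,\xi,s,t)$ of degree $\lceil1/\epsilon\rceil$. The derivatives of order $\nu$ of the remainder are $O(\tau\la^{-1}\vr^{|\nu|})$, and $\vr\le1/\beta$. Hence \eqref{packet} gives, modulo $O(\la^{-\infty})$,
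\begin{equation}\label{action}
z_{w'}u_\psi=u_{\Pi\psi}+\vr^{-2}u_{\psi'},\qquad z_wu_\psi=u_{\beta(\partial_{t_j}\Pi)\psi}+\vr^{-2}u_{\psi''}.
\end{equation}

\medskip\noindent\textbf{Step 4. Most packets are annihilated.} We use the equivalence of norms on polynomials of bounded degree, rescaled to $Q$. There are two kinds of good cubes.

\emph{(a) $\sup_Q|\beta\partial_{t_j}\Pi|\le\vr^{-2}$.} By \eqref{action}, $z_wu_\psi=\vr^{-2}u_{\psi'}$ modulo $O(\la^{-\infty})$. With $\one=\one_{\{|z_w|\ge1/\vr\}}$, this gives $\|\one u_\psi\|\le\vr^{-1}\|\one u_{\psi'}\|+O(\la^{-\infty})$. By iteration, $\one u_\psi=O(\la^{-\infty})$.

\emph{(b) $\inf_Q|\Pi|\ge\vr^2$ and $\sup_Q|\Pi|\le2\inf_Q|\Pi|$.} Then $\psi'=\vr^2\psi/\Pi$ is adapted, and \eqref{action} gives
\[
u_\psi=\vr^{-2}z_{w'}u_{\psi'}+\vr^{-4}u_{\psi''}+O(\la^{-\infty}).
\]
By iteration, $\one_{\{|z_{w'}|\le\vr\}}u_\psi=O(\la^{-\infty})$.

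In both cases Lemma \ref{spec} gives $\|b[z]u_\psi\|\lesssim\la^{-B}\la^{r/2}|Q|^{1/2}$. Since $U[\varphi]^*$ is bounded from $L^2$ to $L^1$, all these cubes together contribute $O(\la^{-1})$ to \eqref{goal}.

Call the other cubes \emph{bad}. On a bad cube, either $\sup_Q|\Pi|>2\inf_Q|\Pi|$, or else $\sup_Q|\Pi|\le2\vr^2$ and $\sup_Q|\beta\nabla\Pi|>\vr^{-2}$. In either event $\Pi\ne0$ and
\[
\sup_Q|\Pi|\lesssim\vr^4\beta\sup_Q|\nabla\Pi|.
\]
Hence $|\Pi|\lesssim\vr^4\beta|\nabla\Pi|$ on a fixed proportion of $Q$. Applying Lemma \ref{poly} in each group, we find
\begin{equation}\label{bad}
\sum_{Q\text{ bad}}|Q|\lesssim\vr^{r+n+4}\beta .
\end{equation}

\medskip\noindent\textbf{Step 5. The remaining packets do not spread.} In view of \eqref{bad}, it remains to prove
\begin{equation}\label{one}
\|U[\varphi]^*b[z]u_\psi\|_{L^1(dy)}\lesssim\la^{r/2}|Q| .
\end{equation}
Choose $(\xi_Q,t_Q)\in Q\cap\supp\theta$. Let $Z$ stand for any component of
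\[
\beta^{-1}(x'-x_0),\qquad\beta^{-1}(\la^{-1}D_{x'}-\xi_Q),\qquad\beta^{-1}(t-t_Q).
\]
Let $|u'|_\nu$ be the largest of the norms $\|Z_1\cdots Z_iu'\|$ with $0\le i\le\nu$. Since $\la\beta^2\ge1$, we have $|u_\psi|_\nu\lesssim\la^{r/2}|Q|^{1/2}$.

Every word in $W$ contains a letter $X$. Therefore
\begin{equation}\label{gen}
\omega\cdot z=c\cdot D_t+\la\Op(a),
\end{equation}
where $c$ and all Schwartz seminorms of $a$ are $O(\beta|\omega|/\Lambda)$. All iterated commutators of $\omega\cdot z$ with the $Z$'s are thus $O(|\omega|)$. Duhamel's formula and induction on $\nu$ give $|e^{i\omega\cdot z}u'|_\nu\lesssim\langle\omega\rangle^\nu|u'|_\nu$. It follows that $u'=b[z]u_\psi$ satisfies $|u'|_\nu\lesssim\la^{r/2}|Q|^{1/2}$.

Let $y_Q$ be the $y$-component of the point with coordinates $(x_0,\xi_Q,s,t_Q)$. Then $y-y_Q$ is a combination of $x'-x_0$, $S_{x'}-\xi_Q$ and $t-t_Q$ with smooth coefficients. In the integral defining $U[\varphi]^*u'$, integration by parts turns $S_{x'}-\xi_Q$ into $\la^{-1}D_{x'}-\xi_Q$. Repeating this and using the $L^2$ bound for $U$, we get
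\[
\big\|\langle(y-y_Q)/\beta\rangle^\nu\,U[\varphi]^*u'\big\|_{L^2(dy)}\lesssim|u'|_\nu .
\]
For $\nu>r+n$, the Cauchy--Schwarz inequality gives \eqref{one}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Set $\sigma(1)=\sigma(\infty)=0$. As a function of $1/p$, the exponent $r/p^*+\sigma(p)$ is continuous and piecewise linear. It can break only at $p=2$ and at the values $p=(k+l)/k$, where $(k,l)$ is a vertex. Since $T_\la$ is uniformly bounded on $L^1$ and $L^\infty$, it suffices to treat these exponents. Passing to the adjoint interchanges the $R_i$ and the $L_j$, so we may also assume $p\ge2$.

\medskip\noindent\textbf{Case (i) $p=(k+l)/k$ for a vertex with $k<l$.} We claim that whenever $\alpha_0,\beta_0>0$ and $\la\alpha_0^k\beta_0^l=1$,
\begin{equation}\label{K}
\la^{r/2}|\langle T_\la f,g\rangle|\lessapprox(\alpha_0\beta_0)^{1/2}\|f\|_2\|g\|_2+\beta_0\la^{r/2}\|f\|_\infty\|g\|_1 .
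\end{equation}
If $\beta_0\ge\vr^{-5}$, this is the trivial $L^\infty$ bound. If $\alpha_0\ge\vr^{-5}$, then $\alpha_0\beta_0=\la^{-1/l}\alpha_0^{1-k/l}\ge\vr^{-5}\la^{-1/l}$. The claim then follows from \eqref{uv} and Lemma \ref{vertex} with $v'=v$ and $\alpha=1/\vr$.

Otherwise put $\alpha=\vr^4\alpha_0$ and $\beta=\vr^4\beta_0$. Then $\alpha\ge\la^{-1/k}$ and $\beta\ge\la^{-1/l}\ge\la^{-1/2}$, so Proposition \ref{dec} applies. Lemma \ref{vertex} and \eqref{short} give
\begin{equation}\label{Ypart}
|\langle E_Yv,u\rangle|\lessapprox(\la\alpha^k)^{-\frac1{2l}}\alpha^{1/2}\|f\|_2\|g\|_2\lessapprox(\alpha_0\beta_0)^{1/2}\|f\|_2\|g\|_2 .
\end{equation}
Together with \eqref{uv}, \eqref{split} and \eqref{infty}, this proves \eqref{K}. By approximation, \eqref{K} holds for bounded measurable $f$ and $g$.

Let $|f|\le\one_F$ and $|g|\le\one_E$, and choose $\alpha_0/\beta_0=\la^r|E|/|F|$. Since $\alpha_0^{1/p}\beta_0^{1/p'}=\la^{-1/(k+l)}$, each term on the right of \eqref{K} is at most
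\[
\beta_0\la^{r/2}|E|=\la^{\frac r2-\frac rp-\frac1{k+l}}|F|^{1/p}|E|^{1/p'} .
\]
This is \eqref{mainest} in restricted weak type form. Real interpolation with $L^1$ and $L^\infty$ gives strong bounds at exponents arbitrarily close to $p$ on both sides. The Riesz--Thorin theorem then gives \eqref{mainest}, since $\epsilon$ is arbitrary.

\medskip\noindent\textbf{Case (ii) $p=2$.} For every vertex, Lemma \ref{vertex} gives
\[
|\langle v,u\rangle|\lessapprox\la^{-1/(2\max\{k,l\})}\|f\|_2\|g\|_2.
\]
This suffices unless the diagonal crosses the interior of a bounded edge of $\cN$. Let such an edge lie on the line $ak+bl=1$. Then $a,b>0$ and $\sigma(2)=(a+b)/2$. Use Proposition \ref{dec} with $\alpha=\vr^4\la^{-a}$ and $\beta=\vr^4\la^{-b}$. As in \eqref{Ypart}, the endpoint of the edge with $k<l$ gives $|\langle E_Yv,u\rangle|\lessapprox\la^{-(a+b)/2}\|f\|_2\|g\|_2$. The other endpoint gives the same bound for $\langle v,E_Xu\rangle$, by the second halves of Lemma \ref{vertex} and \eqref{short}. \hfill$\Box$

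\begin{remark}\label{sharp}
Given $\cN$, let $S=x'\cdot y'+\sum s^kt^l$, with the sum over the vertices, and let $\varphi(0)\ne0$. For $p\ge2$, take a supporting line $ak+bl=1$ of $\cN$ with $a,b\ge0$ and $a/p+b/p'=\sigma(p)$. Let $f$ be the indicator function of $\{|y'|\le c,\ |t|\le c\la^{-b}\}$. Then $|T_\la f|\gtrsim\la^{-b}$ on $\{|x'|\le c/\la,\ |s|\le c\la^{-a}\}$. Hence $\|T_\la\|_p\gtrsim\la^{-r/p-\sigma(p)}$, and duality covers $p<2$.

With $r=d-2$, the Radon transform $\int f(y,x_d+S(x,y))\varphi(x,y)\,dy$ has the same polygon. Testing it on functions $e^{i\la y_d}f(y)$, cut off in $y_d$, shows that the threshold in Theorem \ref{fio} is optimal as well.
\end{remark}

\section{Proofs of Theorems \ref{exact} and \ref{fio}}

\begin{proof}[Proof of Theorem \ref{exact}]
The function $f=e^{-i\la S(0,y)}\one_{\{|y|\le c\}}$ has $|T_\la f|\gtrsim1$ for $|x|\le c/\la$. This gives the lower bound.

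For the upper bound we use an $\epsilon$-removal argument related to that of Tao \cite{T}. Let $|f|\le\one_F$, with $F$ in the unit ball, and let $E=\{|T_\la f|>\delta\}$. We may assume $\delta\lesssim1$. By real interpolation, it suffices to prove
\begin{equation}\label{weak}
\delta^p|E|\lesssim\la^{-d}|F|
\end{equation}
for each $p>l+1$. Since $(1,l)$ is a type, Theorem \ref{main} gives $\delta^{l+1}|E|\lesssim\la^{-d+\epsilon}|F|$. Put $\kappa=1/(4l(l+1))$. If $\delta\le\la^{-\kappa}$, then \eqref{weak} follows by taking $\epsilon$ small. If $\delta>\la^{-\kappa}$, the same inequality gives
\begin{equation}\label{small}
|E|\lesssim\la^{-d+\frac1{2l}} .
\end{equation}

Assume \eqref{small}, and divide $\R^d$ into cubes $Q$ of side $\la^{-1/2}$ with centers $x_Q$. Splitting $E$ into $2^d$ parts, we may suppose that the cubes meeting $E$ are $\la^{-1/2}$-separated. For $x\in Q$, define $T'f(x)$ by inserting the factor $\gamma(H(x_Q,y)/\mu)$ into \eqref{T}, where $\mu=c\delta^{l-1}$. In the coordinates of \eqref{fields} we have $\partial_t^{l-1}H\ne0$, so the set $\{y:|H(x_Q,y)|\le2\mu\}$ has measure $O(\mu^{1/(l-1)})$. For small $c$, it follows that $|T'f|>\delta/2$ on $E$. We claim that
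\begin{equation}\label{TE}
\|\one_ET'T'^*\one_E\|_2\lesssim\la^{-d}\mu^{-1}.
\end{equation}
This gives $\delta^{l+1}|E|\lesssim\la^{-d}|F|$, and hence \eqref{weak}.

On a single cube, $\la S$ differs from its linearization in $x$ by a function with bounded derivatives in $\la^{1/2}(x-x_Q)$. A Fourier series in this variable reduces $\one_QT'$ to operators with phase $\la(x-x_Q)\cdot S_x(x_Q,y)$ and amplitudes independent of $x$. The map $y\mapsto S_x(x_Q,y)=(\xi,q)$ is at most $l$-to-one, because $\partial_t^lq\neq0$. Its Jacobian is $\gtrsim\mu$ on the support of the amplitude. Plancherel's theorem therefore gives $\|\one_QT'\|_2^2\lesssim\la^{-d}\mu^{-1}$. This bounds the diagonal blocks in \eqref{TE}.

For each unit vector $e=(e',e_d)$, the function $e\cdot S_x(0,y)=e'\cdot\xi+e_dq$ has a nonzero derivative of some order between $1$ and $l$ at $y=0$. By compactness and van der Corput's lemma \cite[Ch.~VIII, \S2.2]{St}, the kernel of $T'T'^*$ is $O(\mu^{-1}\la^{-1/(2l)})$ at pairs of points that are $\la^{-1/2}$-separated. Schur's test and \eqref{small} now bound the off-diagonal part of \eqref{TE}.
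\end{proof}

\begin{proof}[Proof of Theorem \ref{fio}]
We put $F$ in the setting of Section 3, with $r=d-1$ and $m=n=1$. We then show that homogeneity improves the factor $\la^{r/2}$ in \eqref{infty} to $\la^{(r-1)/2}$.

\medskip\noindent\textbf{Step 1. Coordinates.} The two symplectic forms pull back to the same form $\varpi$ on $\cC$, and its kernel at $c$ is spanned by $L$ and $R$. The vector $d\pi_L(R)$ spans the symplectic complement of the range of $d\pi_L$. It is not vertical, because $\cC\to\R^d_x$ is a submersion. So we can choose $x=(x',s)$ with $Rs\ne0$, and likewise $y=(y',t)$ with $Lt\neq0$. Since $Ls=Rt=0$ at $c$, the slices $\{s,t\text{ constant}\}$ are transversal to $\ker\varpi$, and hence symplectic.

Write the covector over $x$ as $(\xi,q)$. Then $(x',\xi,s,t)$ are coordinates on $\cC$, the function $q$ is homogeneous of degree one in $\xi$, and the same holds on the $y$ side. The canonical one-forms also agree on $\cC$, so $\xi\cdot dx'+q\,ds$ annihilates $R$ at $c$. Thus $\xi\ne0$, and each slice is the graph of a homogeneous canonical transformation. After a change of the coordinates $x'$ \cite[\S21.2]{H}, we may assume that $(y',\xi)$ are coordinates on the slices, and that $\xi=\xi_0=(0,\dots,0,1)$ at $c$.

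The field $L$ in \eqref{fields} is a kernel field of $\pi_L=(x',s,\xi,q)$, whose determinant is $\partial_tq$. The field $R$ in \eqref{fields} is the unique field with $Rs=1$ and $Rt=0$ that is $\varpi$-orthogonal to the slices. It therefore equals $\partial_s$ in the coordinates coming from the $y$ side, and so is a kernel field of $\pi_R$. Hence the fields \eqref{fields} define the polygon $\cN$.

\medskip\noindent\textbf{Step 2. The $L^2$ estimates.} For fixed $s$ and $t$, the kernel of $F$ defines a Fourier integral operator of order $\mu+\frac12$ on $\R^r$, associated with the slice. Decompose its symbol according to the size of $\xi$. Modulo a smoothing operator,
\[
F=\sum_\la\la^{\mu+\frac12}F_\la,\qquad F_\la f(\cdot,s)=\int U(s,t)f(\cdot,t)\,dt.
\]
Here $\la$ runs through a geometric sequence, and $U(s,t)$ has order zero and symbol supported where $\xi/\la$ is close to $\xi_0$. Put $v=U(s,t)f(\cdot,t)$. The operators $U(s,t)$ are uniformly bounded on $L^2$, and the principal symbol of $P_Y$ vanishes on $\cC$. By the calculus of \cite[Ch.~25]{H}, \eqref{uv} and \eqref{ell} hold with $F_\la$ in place of $\la^{r/2}T_\la$. The proofs of Lemma \ref{vertex}, \eqref{split} and \eqref{short} use nothing else about $v$, so these results hold too.

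\medskip\noindent\textbf{Step 3. The $L^\infty$ estimate.} We recall the basic estimate of \cite{SSS}; see also \cite[Ch.~IX, \S4]{St}. Let $\Phi(y',\xi)$ be homogeneous of degree one in $\xi$, with $\det\Phi_{y'\xi}\ne0$. Let $a$ be smooth with small support. Let $\psi$ be a bump adapted to a sector in $\{|\xi|\approx1\}$ of aperture $\beta\ge\la^{-1/2}$. Then
\begin{equation}\label{sss}
\Big\|\int e^{i(\Phi(y',\xi)-x_0\cdot\xi)}a(y',\xi/\la)\psi(\xi/\la)\,d\xi\Big\|_{L^1(dy')}\lesssim(\beta\la^{1/2})^{r-1},
\end{equation}
since each subsector of aperture $\la^{-1/2}$ contributes $O(1)$. In particular $\|F_\la\|_\infty\lesssim\la^{(r-1)/2}$, and by symmetry the same bound holds on $L^1$.

In Steps 3 and 4 of the proof of Proposition \ref{dec}, let $Q$ now be cubes of side $\beta$ in the $r$ variables $(\xi_1/\xi_r,\dots,\xi_{r-1}/\xi_r,t)$. Adapted functions may depend in addition on $\xi_r\approx1$, and the pieces of $\theta$ are smooth at unit scale in that variable. On $\Omega$, the symbol $h_{w'}$ is homogeneous of degree one modulo $O(\la^{-1})$. Hence \eqref{action} holds with $\xi_r\Pi$ in place of $\Pi$, where $\Pi$ is a polynomial in the new variables. The treatment of good cubes and the bound \eqref{bad} are unchanged.

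For a bad cube, write $b[z]=\int\hat b(\omega)e^{i\omega\cdot z}d\omega$ and discard the negligible part $|\omega|>\vr$. By \eqref{gen}, $e^{i\omega\cdot z}$ is a translation in $t$ of size $O(\beta)$, followed for each $t$ by the time-one propagator of a family $\la\Op(a_\tau)$. The symbols $a_\tau$ are $O(\beta)$, and they are homogeneous on $\Omega$ modulo $O(\la^{-1})$. This propagator is a Fourier integral operator with uniformly bounded amplitude \cite[Chs.~10, 11]{Z}. Its canonical transformation is close to the identity, and is homogeneous near $\overline{\mathcal O}\times\supp\theta$.

By the composition theorem, $U(s,t)^*\big(e^{i\omega\cdot z}u_\psi\big)(\cdot,t)$ has the form in \eqref{sss}, up to a constant of modulus one and an error $O(\la^{-\infty})$. It vanishes outside a $t$-interval of length $O(\beta)$. Each bad cube thus contributes $O(\la^{(r-1)/2}|Q|)$, and \eqref{infty} holds with $\la^{(r-1)/2}$.

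\medskip
We can now repeat Section 5, choosing $\alpha_0/\beta_0=\la^{r-1}|E|/|F|$. The result is
\[
\|F_\la\|_p\lessapprox\la^{(r-1)|\frac12-\frac1p|-\sigma(p)} .
\]
Since $r-1=d-2$, the sum over $\la$ converges under the stated condition on $\mu$.
\end{proof}

\end{document}
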